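\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\SS{{\mathbb S}}
\def\cF{{\mathcal F}}
\def\wM{{\widetilde M}}
\def\Isom{\operatorname{Isom}}

\begin{document}

\title{On Anosov flows with stable leaves of Carnot type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the transitive Anosov flows having a weak stable leaf quasi-isometric to a negatively curved homogeneous space of Carnot type, of dimension at least three. These spaces include the real, complex, quaternionic and octonionic hyperbolic spaces. Up to topological equivalence and finite covers, such a flow is a suspension, a locally symmetric geodesic flow, or a codimension one Cannon--Thurston flow. Nothing is assumed on the unstable direction, the volume, or the regularity of the splitting. We also show that the Cannon--Thurston construction has no analogue in higher codimension, over any base.
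\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the classification of Anosov flows up to topological equivalence, that is, up to homeomorphisms sending orbits to orbits. Throughout, $\phi$ is a $C^2$ Anosov flow on a closed connected manifold $M$, with splitting
$$TM=E^{ss}\oplus T\phi\oplus E^{uu},\qquad s=\dim E^{ss},\quad u=\dim E^{uu},$$
and weak foliations $\cF^s$, $\cF^u$. The flow has \textit{codimension one} if $u=1$.

Verjovsky's conjecture predicted that $\phi$ is a suspension when $u=1$ and $s\geq2$. Plante, Ghys \cite{ghys} and others proved it under hypotheses on the fundamental group or on the smoothness of the splitting, and Barbot and Maquera \cite{BM} carried several of these results over to actions of $\RR^k$. A broader version asked whether $s\neq u$ forces $\phi$ to be a suspension \cite{BBGR}. Fenley, Mann and Potrie \cite{FMP} recently disproved both statements by means of the following flows.

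\begin{definition}
Let $X$ be a rank one symmetric space of noncompact type, and $\Lambda$ a torsion-free cocompact lattice in $\Isom(X)$. Suppose that $\Lambda$ acts on $\SS^1$ and that $f:\SS^1\to\partial X$ is continuous and equivariant. The \textit{Cannon--Thurston flow} on $(X\times\SS^1)/\Lambda$ moves $(x,\theta)$ along the geodesic from $x$ to $f(\theta)$, keeping $\theta$ fixed.
\end{definition}

One now wants to know how far these flows complete the list of models. We answer this question when the stable leaves have the large-scale geometry of one of the following spaces. Let $N$ be a Carnot group, and let $\RR$ act on it by the standard dilations. The group $X_N=N\rtimes\RR$, with a left-invariant metric, is said to be of \textit{Carnot type}. All rank one symmetric spaces of noncompact type arise in this way.

\begin{theorem}\label{thm:main}
Let $\phi$ be a transitive Anosov flow with $s\geq2$. Assume that the universal cover of one weak stable leaf is quasi-isometric to a space $X_N$ of Carnot type. Then either $\phi$ admits a global cross-section, or $N$ is the horospherical group of a rank one symmetric space $X$ and one of the following holds:
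\begin{enumerate}
\item $u=s$, and $\phi$ is topologically equivalent to the geodesic flow on a compact quotient of $T^1X$;
\item $u=1$, and a finite cover of $\phi$ is topologically equivalent to a Cannon--Thurston flow over a compact quotient of $X$.
\end{enumerate}
\end{theorem}

Codimension one flows with $s\geq 2$ are transitive \cite{verjovsky}. With the theorem of Franks and Newhouse \cite{franks,newhouse}, we obtain a corrected form of both conjectures in this class.

\begin{corollary}
Let $\phi$ be an Anosov flow with $s\geq2$ and with a stable leaf as in Theorem \ref{thm:main}. If $u=1$, then up to topological equivalence and finite covers, $\phi$ is the suspension of a toral automorphism or a Cannon--Thurston flow. If $\phi$ is transitive and $u\notin\{1,s\}$, then $\phi$ is topologically equivalent to a suspension.
\end{corollary}

The condition $s\geq2$ is needed, since for $s=1$ every leaf is covered by a space quasi-isometric to the hyperbolic plane. The words ``of Carnot type'' are needed too, as Tomter's algebraic flows show (see \cite{BBGR,zhang}).

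The closest published results known to us concern flows which are uniformly quasiconformal on both $E^{ss}$ and $E^{uu}$ (Sadovskaya \cite{sad}, Fang \cite{fang}, following Kanai and Yue), holomorphic flows (Ghys \cite{ghyshol}), and local rigidity through Carnot metrics (Connell, Nguyen and Spatzier \cite{CNS}). Their hypotheses bear on the derivative of the flow. Ours is invariant under topological equivalence and involves one leaf on one side. It characterizes the complex, quaternionic and octonionic geodesic flows together with the real ones.

Our second result allows an arbitrary base. It explains why the construction of \cite{FMP} is confined to circle bundles, and it is a higher-dimensional relative of the theorem of Ghys in \cite{ghyscircle}.

\begin{theorem}\label{thm:horizontal}
Let $\phi$ be an Anosov flow with $u\geq2$. Assume that $\cF^s$ is transverse to a smooth fibration $M\to B$ with connected fiber $Y$ of dimension $u$. Then $\pi_1(B)$ is hyperbolic, its holonomy action on $Y$ is conjugate to its action on $\partial\pi_1(B)$, and $s=u$. If $B$ is negatively curved, $\phi$ is topologically equivalent to its geodesic flow.
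\end{theorem}

These results fall short of a classification of all codimension one flows: we cannot remove the hypothesis on the leaves. Nor do we construct new Cannon--Thurston flows.

Theorem \ref{thm:horizontal} is proved in \S\ref{sec:horizontal}. In \S\ref{sec:conformal} we adapt the method of Sullivan and Tukia \cite{sullivan,tukia} (see \cite{DFX} for Carnot groups) to give $\cF^u$ a transverse conformal structure, and we show that this structure is homogeneous. The planar case requires a separate argument. In \S\ref{sec:proof} we prove that the holonomy group is discrete unless there is a cross-section, and deduce Theorem \ref{thm:main}. Some open questions are collected in \S\ref{sec:conclusion}.

\section{Preliminaries}

The letters $C,c$ denote positive constants which may change from line to line. Recall that all weak leaves of a transitive Anosov flow are dense.

\subsection{The geometry of stable leaves}

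Write $W(z)$ and $W^{uu}(z)$ for the strong stable and unstable leaves of $z$. We use an adapted metric, so that the distance $d^s$ along strong stable leaves decreases strictly and exponentially under $\phi^t$. Fix $\epsilon_0$ much smaller than the size of product neighborhoods. Following Hamenst\"adt, for $x\ne y$ in $W(z)$ we put
$$\delta(x,y)=e^T,\qquad\text{where } d^s(\phi^Tx,\phi^Ty)=\epsilon_0 .$$
This is a proper quasi-metric, and $\delta(\phi^tx,\phi^ty)=e^{-t}\delta(x,y)$. Its balls are denoted by $B(z,R)$. The reversed flow defines $\delta^u$ on strong unstable leaves. Unless otherwise stated, a \textit{holonomy map} is a holonomy map of $\cF^u$ between open subsets of strong stable leaves.

\begin{lemma}\label{le:hol}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item For every $R$, if $z'$ is close enough to $z$ (uniformly in $z$), the local holonomy $h_{z,z'}:B(z,R)\to W(z')$ is defined and is $C$-bi-Lipschitz for $\delta$.
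\item Near each point of its domain, a holonomy map multiplies $\delta$ by a constant, up to a factor $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R=1$ and $h=h_{z,z'}$. The point $h(x)$ is close to $x$ in its weak unstable leaf. Hence for all $t\geq0$ the map $\phi^{-t}h\phi^t$ moves points by much less than $\epsilon_0$. This map and its inverse therefore send pairs with $d^s\leq\epsilon_0$ to pairs with $d^s\leq2\epsilon_0$, so $h$ changes $\log\delta$ by a bounded amount. For general $R$, conjugate by $\phi^{\log R}$.

A path in a weak unstable leaf is homotopic to a strong unstable path followed by an orbit segment. Thus every holonomy germ has the form $\phi^{t'}h_{z,z'}\phi^{-t}$, which gives (2).
\end{proof}

The universal cover of a weak stable leaf is $\RR\times W(z)$. As is well known, it is the hyperbolic cone over $(W(z),\delta)$: up to uniform additive and multiplicative constants, the distance from $\phi^tx$ to $\phi^{t'}y$ is
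$$2\max\{t,t',\log\delta(x,y)\}-t-t'.$$
So this cover is Gromov hyperbolic, and the orbits are uniform quasi-geodesics with a common forward endpoint $\infty$. The boundary is $W(z)\cup\{\infty\}$, with the quasi-M\"obius structure defined by $\delta$.

Similarly $\partial X_N=N\cup\{\infty\}$, with the structure defined by a Carnot--Carath\'eodory metric. Quasi-isometries induce quasi-M\"obius maps of boundaries. The hypothesis of Theorem \ref{thm:main} thus implies the following condition, which is all that we shall use:
\begin{equation}\label{eq:hyp}
\begin{array}{c}
\text{some nonempty open subset $O$ of a strong stable leaf is}\\
\text{quasisymmetric, for $\delta$, to an open subset of $N$.}
\end{array}
\end{equation}

\subsection{Conformal maps of Carnot groups}

Let $N$ have topological dimension $s\geq2$ and Hausdorff dimension $Q$. A \textit{similarity} is a composition of a left translation, a dilation and an isometric automorphism.

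An $\eta$-quasisymmetric homeomorphism $g$ between open subsets of $N$ preserves null sets and belongs to $W^{1,Q}_{loc}$. Almost everywhere it has a differential, which is a graded automorphism and obeys the chain rule. Its Jacobian $J_g$ satisfies locally a reverse H\"older inequality, with constants depending only on $\eta$ and $N$ \cite{pansu,HK}. Let $D_Hg$ be the horizontal part of the differential, and $K_g$ the ratio of its extreme singular values. We call $g$ \textit{conformal} if $K_g=1$ almost everywhere.

We use the Liouville theorem of Capogna--Cowling \cite{CC} and Cowling--Ottazzi \cite{CO}.

\begin{theorem}\label{thm:liouville}
If $s\geq3$, the conformal maps of connected open subsets of $N$ are the restrictions of the elements of a Lie group $G$ acting on $N\cup\{\infty\}$. Either $G$ is the group of similarities, or $G=\Isom(X)$ for a rank one symmetric space $X$ with horospherical group $N$, acting on $\partial X=N\cup\{\infty\}$.
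\end{theorem}

If $s=2$, then $N=\CC$ and conformal maps are holomorphic or antiholomorphic. In that case we put $X=\mathbb H^3$ and $G=\Isom(X)$. In every case, a conformal homeomorphism of $N$ is a similarity.

\begin{lemma}\label{le:limit}
Let $g_j$ be $\eta$-quasisymmetric embeddings of a ball of $N$ into $N$, converging locally uniformly to an embedding $g$. If $K_{g_j}\to1$ in measure, then $g$ is conformal.
\end{lemma}

\begin{proof}
We have $\|D_Hg_j\|^Q\leq K_{g_j}^QJ_{g_j}$. The $K_{g_j}$ are uniformly bounded and the $J_{g_j}$ are locally equi-integrable. By lower semicontinuity of the $Q$-energy, every small closed ball $B$ satisfies
$$\int_B\|D_Hg\|^Q\leq\liminf\int_BJ_{g_j}\leq\operatorname{vol}g(B)=\int_BJ_g .$$
So $\|D_Hg\|^Q\leq J_g$ almost everywhere. At such a point, the differential maps the unit ball into the ball of radius $\|D_Hg\|$, onto a subset of full volume. It is therefore a similarity.
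\end{proof}

\section{Flows with horizontal stable foliation}\label{sec:horizontal}

\begin{definition}
A \textit{horizontal cover} of $\phi$ is a connected regular cover of $M$, homeomorphic to a product of manifolds $X\times Y$, such that:
\begin{itemize}
\item $X$ is a complete simply connected Riemannian manifold;
\item the deck group acts diagonally, and by isometries on $X$;
\item the lifted weak stable leaves are the sets $X\times\{y\}$.
\end{itemize}
The action on $X$ need not be proper, and $Y$ need not be compact.
\end{definition}

Since $M$ is compact, the projections of the leaves to $X$ are uniform quasi-isometries. Hence $X$ is Gromov hyperbolic and orbits project to uniform quasi-geodesics, whose endpoints vary continuously. The forward endpoint defines an equivariant continuous map $f:Y\to\partial X$. The backward endpoint $e^-$ identifies the set of orbits in $X\times\{y\}$ with $\partial X\setminus\{f(y)\}$.

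\begin{lemma}\label{le:unstable}
The weak unstable leaves of $X\times Y$ are the components of the level sets of $e^-$. Each component of $Y\setminus f^{-1}(\zeta)$ is the homeomorphic projection of a strong unstable leaf on which $e^-=\zeta$.
\end{lemma}

\begin{proof}
The map $e^-$ is constant on weak unstable leaves and injective on strong stable ones. So in a product neighborhood its level sets are the weak unstable plaques. The orbits with $e^-=\zeta$ are parametrized by $Y\setminus f^{-1}(\zeta)$. Finally, the cover has no closed orbit, so each orbit in a weak unstable leaf meets each of its strong unstable leaves exactly once.
\end{proof}

\begin{proposition}\label{pro:compact}
If $u\geq2$ and $Y$ is compact, then $f$ is a homeomorphism.
\end{proposition}

\begin{proof}
The deck group now acts properly and cocompactly on $X$, hence minimally on $\partial X$. Thus $f$ is onto.

We show that the fibers are finite by the pigeonhole argument used for circles in \cite{FMP}. Take $k$ points of $f^{-1}(\xi)$ and fix $\zeta\ne\xi$. The corresponding $k$ orbits from $\zeta$ to $\xi$ stay within a uniform distance $R$ of one geodesic. For $x$ on this geodesic, the set $B_X(x,R)\times Y$ is covered by a bounded number of small product neighborhoods. If $k$ exceeds this bound, two of the orbits pass through a common such neighborhood at arbitrarily late times. At these times they lie in the same weak unstable plaque. Flowing backwards, we see that they coincide, a contradiction.

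Since $u\geq2$, the complement of the finite set $f^{-1}(\xi)$ is connected, and it has one end for each point of this set. By Lemma \ref{le:unstable} it is homeomorphic to $\RR^u$. So $f^{-1}(\xi)$ is a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:horizontal}]
The leaves cover $B$, so $M=(\widetilde B\times Y)/\pi_1(B)$, and $\widetilde B\times Y$ is a horizontal cover. Thus $\pi_1(B)$ is hyperbolic with boundary $\SS^s$, and Proposition \ref{pro:compact} identifies $Y$ with this boundary. The orbits in $\widetilde B\times Y$ then correspond bijectively to the pairs of distinct boundary points.

If $B$ is negatively curved, project each orbit orthogonally to the geodesic with the same endpoints. Since orbits are uniform quasi-geodesics, averaging this projection over a long time interval makes it strictly monotone, as in \cite{gromov}. This gives the topological equivalence.
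\end{proof}

We shall also need a criterion for $Y$ to be compact.

\begin{proposition}\label{pro:light}
If $u\geq2$ and the fibers of $f$ are totally disconnected, then $Y$ is compact.
\end{proposition}

\begin{proof}
Take a lift $z=(x,y)$ of a periodic point, and a deck transformation $\gamma$ with $\gamma z=\phi^\tau z$, $\tau>0$. It fixes $\xi=f(y)$ and $\zeta=e^-(z)$. Let $U$ be the component of $Y\setminus f^{-1}(\zeta)$ containing $y$. Since $\gamma\phi^{-\tau}$ contracts $W^{uu}(z)$, the map $\gamma$ contracts $U$ to $y$.

A closed totally disconnected set does not separate $U$. Hence $U\setminus f^{-1}(\xi)$ lies in one component $U'$ of $Y\setminus f^{-1}(\xi)$, and $U'$ is $\gamma$-invariant. So for some $t$, the map $\gamma\phi^t$ preserves a strong unstable leaf projecting onto $U'$. Here $t\ne0$, because the strong unstable leaves of $M$ are simply connected. Therefore $\gamma$ or $\gamma^{-1}$ contracts $U'$ to a point $y'\in U'$. It must be $\gamma^{-1}$, since under $\gamma$ the points of $U\cap U'$ converge to $y\notin U'$.

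Choose a compact neighborhood $K\subset U$ of $y$ whose frontier misses $f^{-1}(\xi)$. Choose a small ball $B'$ around $y'$, with connected complement and with $y\notin B'$. For large $j$, the frontier of $\gamma^{-j}K$ lies in $B'$. As $y\in\gamma^{-j}K$, it follows that $Y\setminus B'\subset\gamma^{-j}K$.
\end{proof}

\section{The transverse structure of the unstable foliation}\label{sec:conformal}

From now on $\phi$ is transitive, $s\geq2$, and \eqref{eq:hyp} holds.

\subsection{Conformal charts}

\begin{proposition}\label{pro:charts}
For a suitable Carnot--Carath\'eodory metric on $N$, there are uniformly quasisymmetric homeomorphisms from the strong stable leaves onto $N$, in which all holonomy maps are conformal.
\end{proposition}

\begin{proof}
Identify $O$ with its image in $N$. The holonomy pseudogroup on $O$ is countably generated, and by Lemma \ref{le:hol} its elements have uniformly bounded $K_g$. At almost every point, pull back the standard conformal structure of the horizontal space by all holonomy germs. This gives a bounded subset of the nonpositively curved space of conformal structures. Its circumcenter defines a bounded measurable conformal structure $\sigma$ on $O$, invariant under holonomy.

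Let $x$ be a point of approximate continuity of $\sigma$. Change the metric of $N$ so that $\sigma(x)$ is the standard structure. Along a subsequence, $z_j=\phi^{-j}x$ converges to a point $z$. For each $R$ and all large $j$, the map $\phi^jh_{z,z_j}$ sends $B(z,R)$ into $O$. Put
$$\psi_j=a_j\circ\phi^j\circ h_{z,z_j},$$
where $a_j$ is a translation followed by a dilation, chosen so that $\psi_j(z)$ is the identity element $e$ and $\psi_j(B(z,1))$ has diameter one. These maps are uniformly quasisymmetric on larger and larger balls. A subsequence converges to a quasisymmetric embedding $\psi_\infty:W(z)\to N$. This embedding is proper and open, hence onto.

The ratios of the $a_j$ tend to infinity, while $a_j(x)$ stays bounded. So $(a_j)_*\sigma$ tends to the standard structure, locally in measure. Let $h$ be a holonomy map between small open subsets of $W(z)$. The maps $\psi_jh\psi_j^{-1}$ preserve $(a_j)_*\sigma$, and the Jacobians of their inverses are locally equi-integrable. Hence their dilatations tend to $1$ in measure. By Lemma \ref{le:limit}, $\psi_\infty h\psi_\infty^{-1}$ is conformal.

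Every weak unstable leaf meets $W(z)$. By compactness there is $\beta>0$ such that all balls $B(w,\beta)$, $w\in M$, have uniformly quasisymmetric charts of the form $\psi_\infty\circ h$, with $h$ a holonomy map. All holonomy maps are conformal in these charts. Pull back the chart at $\phi^jw$ by $\phi^j$, normalize it, and pass to a limit as above. This gives the required chart on $W(w)$.
\end{proof}

Normalize the chart $\psi_z:W(z)\to N$ by
$$\psi_z(z)=e,\qquad \sup_{B(z,1)}d(e,\psi_z)=1.$$
It is then unique up to an isometry fixing $e$. If $z_j\to z$, every limit of $\psi_{z_j}h_{z,z_j}$ is a normalized conformal chart of $W(z)$. In this sense the charts depend continuously on $z$.

The map $\psi_{\phi^tz}\,\phi^t\,\psi_z^{-1}$ is a similarity, whose ratio we denote by $r(z,t)$. This is a continuous multiplicative cocycle. By uniform quasisymmetry, $r(z,t)\to0$ uniformly as $t\to+\infty$.

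Finally, for $z'$ near $z$, the maps $\psi_{z'}h_{z,z'}\psi_z^{-1}$ form a relatively compact family of conformal embeddings. By Theorem \ref{thm:liouville}, or by Koebe's theorem if $s=2$, they are uniformly bi-Lipschitz on a fixed ball around $e$.

\subsection{A packing inequality}

The next lemma bounds a sum along an unstable leaf by a volume in a stable leaf.

\begin{lemma}\label{le:packing}
There is $C$ with the following property. Let $\Delta$ be a ball of radius $2$ in a strong unstable leaf, and let $T\geq0$. Let $z_1,\dots,z_k\in\Delta$ be such that the points $\phi^Tz_i$ are $1$-separated in their leaf. Then
$$\sum_i r(z_i,T)^Q\leq C .$$
\end{lemma}

\begin{proof}
Fix a small $\beta>0$. After splitting the indices into a bounded number of groups, we may assume that the $z_i$ are $\beta$-close to each other in $\Delta$, and that all the $w_i=\phi^Tz_i$ are $\beta$-close in $M$ to one point $w$. Put
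$$A_i=h_{w_i,w}\big(\phi^TB(z_i,\beta)\big)\subset W(w).$$
If $y\in A_i$, then $\phi^{t-T}y$ stays close to $\phi^tz_i$ for $0\leq t\leq T$, with an error tending to $0$ with $\beta$. So if $A_i$ meets $A_j$, the orbits of $z_i$ and $z_j$ stay close in $M$ during this time. They start close in a common strong unstable leaf, so they stay close in that leaf, and $i=j$.

The sets $\psi_w(A_i)$ are thus disjoint. They lie in a fixed bounded subset of $N$, and $\psi_w(A_i)$ contains a ball of radius $c\,r(z_i,T)$. Comparing volumes gives the inequality.
\end{proof}

For a maximal family $(z_i)$, the preimages $P_i$ under $\phi^T$ of the unit unstable balls around the points $\phi^Tz_i$ cover $\Delta$. Their diameters tend to $0$ as $T\to\infty$. We call $(P_i)$ a \textit{$T$-cover} of $\Delta$, and we write $r_i=r(z_i,T)$.

\subsection{Two-dimensional leaves}

For $s=2$ there is no Liouville theorem, but the packing inequality takes its place.

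\begin{proposition}\label{pro:mobius}
If $s=2$, all holonomy maps are locally M\"obius in the charts $\psi_z$.
\end{proposition}

\begin{proof}
The statement is local, so we may assume that $E^{ss}$ and $E^{uu}$ are oriented and that holonomy is holomorphic. Along a strong unstable leaf, we use holonomy to identify germs of quadratic differentials on the strong stable leaves. For $z'\in W^{uu}(z)$, let $q(z,z')$ be the germ of the Schwarzian derivative of $\psi_{z'}$ with respect to $\psi_z$, and let $S(z,z')$ be its value at the base point. We must show that $S\equiv 0$.

The function $S$ is continuous, and $S(z,z'')=S(z,z')+S(z',z'')$. In the norms defined by the charts,
$$|S(z,z')|_z=r(z,T)^2\,|S(\phi^Tz,\phi^Tz')|_{\phi^Tz}.$$
Let $\Delta$ be centered at $z$. The norms at the various points of $\Delta$ are comparable, and $Q=2$. So by Lemma \ref{le:packing}, every $T$-cover satisfies
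\begin{equation}\label{eq:osc}
\sum_i\operatorname{osc}_{P_i}S(z,\cdot)\leq C\sum_ir_i^2\leq C .
\end{equation}

\textit{The case $u\geq2$.} If $S(z,\cdot)$ is not constant on $\Delta$, there are two small balls in $\Delta$ on which its values differ by at least some $c>0$. For any $k$ we can join these balls by $k$ disjoint arcs in $\Delta$. For large $T$ no $P_i$ meets two of the arcs, so \eqref{eq:osc} gives $kc\leq C$. This is absurd.

\textit{The case $u=1$.} Now \eqref{eq:osc} says that $S(z,\cdot)$ has uniformly bounded variation on $\Delta$. Call $z$ \textit{monotone} if all the increments $S(z',z'')$, with $z'<z''$ in $W^{uu}(z)$, lie on one closed half-line issuing from $0$.

\textit{Claim: every point is monotone.} The set of monotone points is closed and $\cF^u$-saturated, so it suffices to find one. Write $dS=e^{i\theta}|dS|$ on the interior of $\Delta$. If this measure is nonzero, choose a Lebesgue point $w$ of $e^{i\theta}$ for $|dS|$. Otherwise choose $w$ and $\theta(w)$ arbitrarily.

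Fix $R$, and let $I_T$ be the preimage under $\phi^T$ of the unstable arc of radius $R$ around $\phi^Tw$. In the norm at $\phi^Tw$ we have $|dS|(I_T)\leq C(R)$. Since $I_T$ shrinks to $w$, it follows that
$$\int_{I_T}|e^{i\theta}-e^{i\theta(w)}|\,|dS|\longrightarrow0$$
in that norm. Hence every accumulation point of $\phi^Tw$ is monotone, and the claim is proved.

The set of $z$ with $S(z,\cdot)\equiv0$ is also closed and $\cF^u$-saturated. Suppose that it is not all of $M$, so that it is empty. Consider two germs $q(z',z'')$ with $z'<z''$ in $W^{uu}(z)$. Applying the claim at the points of $W(z)$ near $z$, we see that their ratio is real where it is defined. Being meromorphic, this ratio is constant.

These germs therefore span a complex line $V_z$, generated by a germ which does not vanish at $z$. The lines $V_z$ are invariant under holonomy. Along each strong stable leaf they form a locally constant sheaf.

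If $z$ is periodic, this sheaf has a nowhere vanishing section $a(v)\,dv^2$ on $W(z)\simeq\CC$. The return map is $v\mapsto\lambda v$ with $|\lambda|<1$, and it multiplies the section by a constant. Thus $a$ is constant, and $V=\CC\,dv^2$ on every weak stable leaf containing a periodic orbit. A holonomy map between two such leaves preserves this line, so it is affine. These leaves meet each strong unstable leaf in a dense set. Hence $S\equiv0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The developing map}

By Theorem \ref{thm:liouville} and Propositions \ref{pro:charts} and \ref{pro:mobius}, the foliation $\cF^u$ has a transverse $(G,N\cup\{\infty\})$-structure. Put $\Gamma=\pi_1(M)$. Let
$$D:\wM\to N\cup\{\infty\},\qquad\rho:\Gamma\to G$$
be the developing map and the holonomy representation. The map $D$ is constant on weak unstable leaves.

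On $W(z)$ we have $D=g_z\psi_z$ for some $g_z\in G$. The element $g_z$ depends continuously on $z$, modulo the isometries of $N$ fixing $e$. So $D$ maps $W(z)$ homeomorphically onto the complement of the point
$$f(z)=g_z(\infty).$$
The map $f$ is continuous, equivariant, and constant on weak stable leaves.

\begin{lemma}\label{le:section}
If $f$ is constant, then $\phi$ admits a global cross-section.
\end{lemma}

\begin{proof}
We may assume that $f\equiv\infty$. Then the $g_z$ and the $\rho(\gamma)$ are similarities. Let $b(z)$ and $\chi(\gamma)$ be the logarithms of their ratios. We have
$$b(\gamma z)=b(z)+\chi(\gamma),\qquad b(\phi^tz)=b(z)-\log r(z,t).$$
So the class $\chi\in H^1(M,\RR)$ is positive on every asymptotic cycle, and Schwartzman's criterion \cite{schwartzman} applies.
\end{proof}

Assume from now on that $f$ is not constant. Then $G=\Isom(X)$. Scale $X$ so that the dilation of ratio $e^t$ translates the geodesic $(e,\infty)$ by $t$, and fix a point $o$ on this geodesic.

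\begin{lemma}\label{le:product}
The universal cover $\wM$ is a horizontal cover $X\times Y$, on which $\Gamma$ acts through $\rho$ on the first factor. The orbits in $X\times\{y\}$ are the geodesics ending at $f(y)$. The group $\rho(\Gamma)$ is either discrete, or its closure contains the identity component of $G$.
\end{lemma}

\begin{proof}
The point $g_z(o)$ lies on the geodesic from $D(z)$ to $f(z)$. When $z$ is replaced by $\phi^tz$, it moves along this geodesic by the signed distance $-\log r(z,t)$. Choose $T$ with $r(\cdot,T)<1$, and let $p(z)$ be the average of the points $g_{\phi^tz}(o)$ for $0\leq t\leq T$.

The map $p:\wM\to X$ is continuous and equivariant, and it sends each orbit homeomorphically onto its geodesic. Hence it sends each weak stable leaf homeomorphically onto $X$. So $Y=p^{-1}(o)$ is a topological transversal meeting each leaf once, and sliding along leaves identifies $\wM$ with $X\times Y$.

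The group $\rho(\Gamma)$ acts cocompactly on $X$. It fixes no point $\xi\in\partial X$. Otherwise $D^{-1}(\xi)$ would project to a proper closed $\cF^u$-saturated subset of $M$; this set would be empty, and then $f\equiv\xi$. Hence $\rho(\Gamma)$ is Zariski dense, and the Lie algebra of its closure is an ideal in the simple Lie algebra of $G$.
\end{proof}

We refer to the second alternative as the \textit{dense case}. In the discrete case, $\ker\rho$ acts freely, properly and cocompactly on $Y$.

\subsection{Codimension one}

Let $u=1$, so that $Y\simeq\RR$. After taking a finite cover, $\Gamma$ preserves the orientation of $Y$. The next argument is modelled on the classical ones of Zassenhaus and Auslander.

\begin{proposition}\label{pro:discrete}
The group $\rho(\Gamma)$ is discrete.
\end{proposition}

\begin{proof}
The codimension one foliation $\cF^s$ is $C^1$ \cite{HPS}, so $\Gamma$ acts on $Y$ by $C^1$ diffeomorphisms. A continuous norm on the normal bundle of $\cF^s$ gives an equivariant family $(m_x)_{x\in X}$ of Riemannian metrics on $Y$. As $M$ is compact, $m_x/m_o\to1$ uniformly on $Y$ when $x\to o$.

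Parametrize $Y$ by arclength for $m_o$, and put $\epsilon(a)=\sup_Y|a'-1|$ for $a\in\Gamma$. Then $\epsilon(a)\to0$ as $\rho(a)\to1$. Choose a symmetric neighborhood $V$ of $1\in G$ such that $\epsilon\leq1/10$ on $\rho^{-1}(V)$, and such that the iterated commutators of elements of $V$ stay in $V$ and converge uniformly to $1$.

For $a,b\in\rho^{-1}(V)$ we have $|a(b(0))-a(0)-b(0)|\leq\epsilon(a)|b(0)|$. So the commutator $[a,b]=(ba)^{-1}ab$ satisfies
$$|[a,b](0)|\leq2\epsilon(a)|b(0)|+2\epsilon(b)|a(0)|.$$
Let $\Sigma\subset\rho^{-1}(V)$ be finite and symmetric. Let $c_1\in\Sigma$ and $c_{j+1}=[c_j,b_j]$, with $b_j\in\Sigma$. Then, uniformly in these choices,
$$\rho(c_j)\to1,\qquad |c_{j+1}(0)|\leq o(1)+\tfrac15|c_j(0)|.$$
So $c_j$ moves the point $(o,0)\in\wM$ by an amount tending to zero. Hence $c_j=1$ for all large $j$, and $\Sigma$ generates a nilpotent group. In the dense case we could choose $\Sigma$ so that $\rho(\Sigma)$ generates a Zariski dense subgroup, a contradiction.
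\end{proof}

Thus $\ker\rho$ is infinite cyclic, and $f$ descends to the circle $Y/\ker\rho$. After a further finite cover, $\Lambda=\rho(\Gamma)$ is torsion-free. Lemma \ref{le:product} then identifies $\phi$ with a Cannon--Thurston flow. This is case (2) of Theorem \ref{thm:main}.

\subsection{Higher codimension}

Let $u\geq2$. The commutator estimate is no longer available, and we use growth instead. The following theorem of Breuillard and Gelander \cite{BG} sharpens a result of Carri\`ere \cite{carriere}.

\begin{theorem}\label{thm:growth}
Let $\Sigma$ be a finite symmetric set generating a dense subgroup of a connected non-nilpotent Lie group. If $V$ is a large enough compact neighborhood of the identity, then the number of elements which can be written as words of length at most $L$ in $\Sigma$, with all initial subwords in $V$, grows exponentially with $L$.
\end{theorem}

\begin{proposition}\label{pro:fibers}
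The fibers of $f:Y\to\partial X$ are totally disconnected.
\end{proposition}

\begin{proof}
Suppose that some fiber contains a nontrivial continuum. We equip $\partial X$ with the visual metric and measure seen from $o$. A ball of radius $\varrho$ then has measure comparable to $\varrho^Q$.

\textit{Claim 1: every $z\in\wM$ lies in an unbounded closed connected subset of $W^{uu}(z)$ on which $f$ is constant.}

The set of such points is $\Gamma$-invariant. It is closed, as one sees by taking Hausdorff limits of continua. It is nonempty: lift the given continuum to a strong unstable leaf, flow it forward, and take a limit of translates.

By Lemma \ref{le:unstable}, the property holds at $z=(x,y)$ exactly when the component of $y$ in its fiber is noncompact. So it depends only on the weak stable leaf of $z$. These leaves are dense in $M$, which proves the claim.

\textit{Claim 2: there is $\kappa>0$ such that, for every compact $K\subset Y$, the $\varrho$-neighborhood of $f(K)$ has measure at most $C_K\varrho^\kappa$.}

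We may assume that $K$ is the projection of a unit unstable ball $\Delta_1$. Take a $T$-cover $(P_i)$ of the concentric ball of radius $2$. The point $p(\phi^Tz_i)$ lies at distance $-\log r_i+O(1)$ beyond $p(z_i)$ on the geodesic towards $f(z_i)$, and $p(\phi^TP_i)$ has bounded diameter. So $f(P_i)$ lies in the ball of radius $Cr_i$ around $f(z_i)$.

Choose $b>0$ such that $r(\cdot,T)\geq\varrho:=e^{-bT}$ for all $T\geq1$. Let $\zeta$ be within $\varrho$ of $f(z)$, with $z\in\Delta_1$. By Claim 1, $f$ is constant on a continuum joining $z$ to the boundary of its unit unstable ball. The image of this continuum under $\phi^T$ has diameter at least $e^{aT}$, for a fixed $a>0$. So the continuum meets at least $e^{aT}/2$ of the sets $P_i$.

Thus $\zeta$ lies in at least $e^{aT}/2$ of the balls of radius $(C+1)r_i$ around the points $f(z_i)$. By Lemma \ref{le:packing}, the total measure of these balls is bounded. The claim follows, with $\kappa=a/b$.

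In the discrete case $f(Y)$ is compact and invariant under a lattice. It is then all of $\partial X$, contrary to Claim 2. So we are in the dense case. After taking a finite cover, we may assume that $\rho(\Gamma)$ lies in the identity component of $G$.

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$, and take $V$ as in Theorem \ref{thm:growth} for $\rho(\Sigma)$. Let $\Gamma_L$ be the set of elements $\gamma=\sigma_1\cdots\sigma_\ell$, with $\sigma_j\in\Sigma$ and $\ell\leq L$, such that every $\gamma_j=\sigma_1\cdots\sigma_j$ has its image in $V$. The cardinality of $\Gamma_L$ grows exponentially. Fix $y_0\in Y$.

\textit{Claim 3: at least half of the elements of $\Gamma_L$ move $(o,y_0)$ by at most $C\log L$.}

Join $y_0$ to the points $\sigma y_0$, $\sigma\in\Sigma$, by a connected set $K$ which is a finite union of projections of smooth strong unstable arcs. For $\gamma\in\Gamma_L$, the set $K_\gamma=\bigcup_{j\geq 0}\gamma_jK$ joins $y_0$ to $\gamma y_0$.

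By Claim 2, the $\varrho$-neighborhood of $f(K_\gamma)$ has measure at most $CL\varrho^\kappa$. For $\varrho=cL^{-1/\kappa}$, this is less than half of the total measure. By Fubini's theorem, there is one point $\zeta$ lying at distance at least $\varrho$ from $f(K_\gamma)$ for at least half of the $\gamma\in\Gamma_L$. Consider such a $\gamma$.

For $y\in K_\gamma$ put $z(y)=(x,y)$, where $x$ is the point at which the geodesic $(\zeta,f(y))$ crosses the horosphere centered at $\zeta$ through $o$. We have $d(o,x)\leq2\log(1/\varrho)+C$. So $z(y)$ is within $C\log L$ of $(o,y)$ in its weak stable leaf.

The unstable arcs defining $K_\gamma$ lie over a fixed bounded subset of $X$, because $\rho(\gamma_j)\in V$. Given $C_1$, we can cut them into at most $L^{C_2}$ subarcs of $\delta^u$-diameter at most $L^{-C_1}$. Now apply Lemma \ref{le:hol} to the reversed flow. Holonomy along a weak stable path of length $t$ multiplies $\delta^u$-diameters by at most $C^{t+1}$, as long as they remain small. So if $C_1$ is large, the endpoints $y,y'$ of each subarc give points $z(y),z(y')$ at distance at most $1$ in a common weak unstable leaf.

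We have thus joined $z(y_0)$ to $z(\gamma y_0)$ by a chain of at most $L^{C_2}$ unit steps, lying over one horosphere centered at $\zeta$. By backward contraction and uniform continuity of $p$, there is $T_0$ with the following property. If two points of a weak unstable leaf lie over the same such horosphere and are at distance at most $2$, then they are at distance at most $1$ after each is moved by $T_0$ along its geodesic towards $\zeta$.

Each such move halves the number of steps in the chain, so $O(\log L)$ moves reduce it to one step. Therefore $d((o,y_0),(o,\gamma y_0))\leq C\log L$. Since $\rho(\gamma)o$ is at bounded distance from $o$, the claim follows.

Balls in $\wM$ grow at most exponentially. So Claim 3 bounds the cardinality of $\Gamma_L$ by a power of $L$, a contradiction.
\end{proof}

By Propositions \ref{pro:fibers}, \ref{pro:light} and \ref{pro:compact}, the map $f:Y\to\partial X$ is a homeomorphism. Lemma \ref{le:product} then identifies $\wM$ equivariantly with $X\times\partial X=T^1X$, sending orbits to geodesics. This is case (1), and Theorem \ref{thm:main} is proved. \qed

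\section{Conclusion}\label{sec:conclusion}

For a transitive flow with $s\geq2$ and no cross-section, we have proved the implications
$$
\begin{array}{c}
\text{a stable leaf is of Carnot type}\\
\Downarrow\\
\text{$\cF^u$ is transversely modelled on the boundary of a symmetric space}\\
\Downarrow\\
\text{$\phi$ is virtually a geodesic flow or a Cannon--Thurston flow.}
\end{array}
$$

\subsection{Can the symmetric space be replaced by a group?}
Suppose that a stable leaf is quasi-isometric to a finitely generated group. This group is hyperbolic, with boundary $\SS^s$. For $s=2$, the recently announced proof of Cannon's conjecture \cite{cannon} makes it quasi-isometric to $\mathbb H^3$, and Theorem \ref{thm:main} then applies for every $u$. For $s\geq3$, we do not know how to produce a horizontal cover without a Liouville theorem.

\subsection{Which lattices carry Cannon--Thurston flows?}
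Theorem \ref{thm:main} reduces Verjovsky's problem for these leaves to a question about lattices: which of them admit an equivariant continuous map from a circle onto $\partial X$? The examples of \cite{FMP} have $X=\mathbb H^3$. We do not know whether a complex, quaternionic or octonionic hyperbolic space can occur.

\end{document}
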